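\documentclass[12pt]{amsart}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{amssymb}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\sV}{\mathsf V}
\newcommand{\sL}{\mathsf L}
\newcommand{\sW}{\mathsf W}
\newcommand{\sC}{\mathsf C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sch}{\operatorname{sch}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\NO}[1]{{:}#1{:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

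\begin{document}

\title[Free field realizations at admissible level]{Free field realizations of
admissible affine vertex algebras and minimal models of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Wakimoto and Miura constructions embed universal affine vertex algebras and
$\cW$--algebras in free field algebras. At admissible levels they do not descend to the
simple quotients, for which such embeddings have been known only at special levels.

We solve this problem in type $A$. For every $N$ and every admissible level $k$, we embed
the simple affine vertex algebra $L_k(\fsl_N)$, together with all its irreducible ordinary
modules, in a tensor product of free fermions, $\beta\gamma$ systems and half-lattice
vertex algebras. The number of bosonic factors is half the dimension of the associated
variety. We do the same for the simple hook-type $\cW$--algebras. In particular, every
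$\cW_N$ minimal model, unitary or not, is a vertex subalgebra of finitely many free
fermions.

The proof runs a Euclidean algorithm on a family of vertex superalgebras which extend
level-rank duality to fractional levels.
\end{abstract}

\maketitle

\section{Introduction}

Many vertex algebras are best understood as subalgebras of free field algebras, that is, of
tensor products of free fermions, $\beta\gamma$ systems, Heisenberg and lattice vertex
algebras. The universal affine vertex algebra $V^k(\mathfrak g)$ has such a realization at
every level \cite{Wak,FF90}, and so does its principal $\cW$--algebra. These maps are
injective, so they do not kill null vectors. The simple quotients $L_k(\mathfrak g)$ and
$\cW_k(\mathfrak g)$ then appear only as subquotients, for instance as the cohomology of
Felder's complex \cite{Fel}.

It is a basic question whether the simple algebras are themselves subalgebras of free field
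algebras. We are interested in $\mathfrak g=\fsl_N$ at an admissible level
\begin{equation}\label{adm}
k=-N+\frac uv,\qquad \gcd(u,v)=1,\quad u\ge N,\quad v\ge1 .
\end{equation}
For $v\ge N$ the simple principal $\cW$--algebra $\cW_k(\fsl_N)$ is the minimal model
$\cW_N(u,v)$.

For $v=1$ the answer is classical \cite{FK,Fr}. At fractional levels, realizations were
found case by case. Examples are $L_{-1/2}(\fsl_2)$ \cite{FeFr}, $L_{-4/3}(\fsl_2)$
\cite{A05} and $L_{-3/2}(\fsl_3)$ \cite{A16}.

\subsection{Free field realizations of simple quotients}

Two general constructions come close to an answer.

The first is inverse Hamiltonian reduction, which goes back to Semikhatov \cite{Sem}.
Adamovi\'c \cite{A19} embedded $L_k(\fsl_2)$ in the tensor product of a simple Virasoro
algebra and a half-lattice algebra $\Pi$. The analogous results for the simple algebras of
$\fsl_3$ are in \cite{AKR,ACG}. For $\fsl_N$ at generic level, Fehily \cite{Feh} treated the
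hook-type reductions, and Butson and Nair \cite{BN} treated all nilpotent orbits. At an
admissible level this method ends at a $C_2$--cofinite algebra, which is usually not a free
field algebra. The same factor is the irreducible building block in the generalized free field
realizations of Beem, Meneghelli and Rastelli \cite{BMR}.

The second is the Urod construction of Bershtein, Feigin and Litvinov \cite{BFL}, extended
to all ranks by Arakawa, Creutzig and Feigin \cite{ACF}. It embeds $\cW_N(u,u+v)$ in
$\cW_N(u,v)\otimes L_1(\fsl_N)$ when $u,v\ge N$. For example, it places the Lee--Yang model
inside $L_1(\fsl_2)$. For $N=2$ one can iterate it and combine it with \cite{A19} to reach
all admissible levels. For general $N$ the iteration stops as soon as $u$ or $v$ drops below
$N$, and one is left with a non-principal $\cW$--algebra.

We get past this point by letting the rank vary as well. Write $\cF(n)$ for $n$ pairs of free
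fermions and $\cS$ for the $\beta\gamma$ system. Let $\mathbb O_k$ be the nilpotent orbit of
the partition $[v,\dots,v,r]$ of $N$, where $0\le r<v$. Its closure is the associated variety
of $L_k(\fsl_N)$ \cite{Ar15}. We prove the following for all $N$ and all $k$ as in
\eqref{adm}.

\begin{enumerate}
\item For some $n$ there is an embedding
\[
L_k(\fsl_N)\hookrightarrow \cF(n)\otimes\cS^{\otimes a}\otimes\Pi^{\otimes b},
\qquad a+b=\tfrac12\dim\mathbb O_k .
\]
Every irreducible ordinary $L_k(\fsl_N)$--module is a submodule of the right hand side
(Theorem \ref{main}).
\item The simple hook-type $\cW$--algebras at level $k$, with hook length at most $v$, have
realizations of the same kind (Theorem \ref{main}).
\item Every minimal model $\cW_N(u,v)$ is a vertex subalgebra of some $\cF(n)$, and hence of a
positive definite lattice vertex algebra (Corollary \ref{cor-main}).
\end{enumerate}

The induction does not close on affine vertex algebras alone. We put $M=u-N$ and use a
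simple vertex superalgebra $\cE_v(N,M)$ which extends the tensor product of the simple affine
vertex algebras of $\gl_N$ and $\gl_M$, both at shifted level $u/v$. For $v=1$ it consists of
$NM$ pairs of free fermions and a free boson, and the extension is Frenkel's level-rank duality
\cite{Fr}. Up to Hamiltonian reduction and free fermions, we relate these algebras by the moves
\[
(N,M;v)\ \longmapsto\
\begin{cases}
(N-v,M;v)&\text{if } N\ge v,\\
(N,M;v-u)&\text{if } N,M<v \text{ and } u<v,\\
(v-M,v-N;u-v)&\text{if } N,M<v \text{ and } u>v.
\end{cases}
\]
Together with the symmetry in $N$ and $M$, these moves always lead to $v=1$.

The main inputs are Arakawa's semi-infinite Borel--Weil--Bott theorem \cite{Ar14,Ar16} and
the coset theorem of Arakawa, Creutzig and Linshaw \cite{ACL}. For $M=0$ the first move is a
known collapsing level \cite{XY,AvEM}. For $M>0$ it refines the conformal embeddings into
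hook-type $\cW$--algebras found in \cite{CL,CFLN}.

\subsection{Outlook}

Our embeddings do not preserve the standard conformal vectors, and the number of fermions is
not optimal. It would be useful to have closed formulas for the generators. We do not treat
non-admissible levels, nor Lie algebras outside type $A$. The orthogonal and symplectic
level-rank dualities suggest a similar algorithm in the other classical types.

\subsection{Organization}

In Section \ref{sec-hook} we invert the hook-type reductions at non-generic level and show
that they commute with tensoring by free fermions. The algebras $\cE_v(N,M)$ are defined in
Section \ref{sec-E}. Section \ref{sec-rank} establishes the first move, and Section
\ref{sec-den} the other two. The realizations are assembled in Section \ref{sec-main}.

\section{Hook-type reductions and their inverses}\label{sec-hook}

\subsection{Notation}

Vertex algebras may be superalgebras. Homomorphisms preserve the vacuum, but need not
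preserve conformal vectors. The translation operator is $\partial$.

For $\kappa>0$ let $\sV^n_\kappa$ be the universal vertex algebra with currents $x\in\gl_n$ and
\[
x(z)y(w)\sim\frac{[x,y](w)}{z-w}+\frac{(\kappa-n)\tr(xy)+\tr x\,\tr y}{(z-w)^2}.
\]
It is the tensor product of $V^{\kappa-n}(\fsl_n)$ and a Heisenberg algebra of level $\kappa n$.
We call $\kappa$ the shifted level and denote the simple quotient by $\sL^n_\kappa$. For a dominant
$\lambda\in\Z^n$ put $|\lambda|=\sum\lambda_i$. The irreducible module $\sL_\kappa(\lambda)$ has
lowest Sugawara weight $(\lambda,\lambda+2\rho)/2\kappa$, which is positive unless $\lambda=0$.

A \emph{KL vector} is a vector in a finite-dimensional $\gl_n[t]$--submodule on which $t\gl_n[t]$
acts nilpotently and the matrix units $E_{ii}$ act semisimply with integer eigenvalues. A
\emph{KL module} is a $\sV^n_\kappa$--module which consists of KL vectors. By the commutator
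formula, the KL vectors in a vertex algebra with currents form a subalgebra.

The algebra $\cF(n)$ has odd generators with $b_i(z)c_j(w)\sim\delta_{ij}/(z-w)$ and currents
$e_{ij}=\NO{c_ib_j}$. Tensoring with it raises the shifted level by one. The automorphism
\[
\theta(E_{ij})=-(-1)^{i-j}E_{n+1-j,\,n+1-i}
\]
of $\gl_n$ lifts to $\sV^n_\kappa$, $\sL^n_\kappa$ and $\cF(n)$.

The algebra $\cS$ has generators with $\beta(z)\gamma(w)\sim1/(z-w)$. It is a free module over
$\C[x]$, where $x=\gamma_{(-1)}$. Inverting $x$ gives the vertex algebra $\Pi$, which bosonization
identifies with the half-lattice algebra of \cite{A19}. Thus $\cS\subset\Pi\subset V_{II_{1,1}}$.

\begin{lemma}\label{inv}
Taking $\gl_n[t]$--invariants is exact on KL modules. If a simple vertex algebra $A$ is a KL
module for its currents, then the commutant of the currents is simple.
\end{lemma}

\begin{proof}
As in \cite[Lemma 2.1]{ACL}, the invariants form the generalized kernel of the Sugawara operator
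$L_0$, since $L_0$ is locally finite and has no negative eigenvalues. This gives exactness. The
projection $p$ onto the generalized kernel commutes with the modes of the commutant. If $I$ is a
non-zero ideal of the commutant, then $\mathbf 1=\sum i_{(j)}a$ with $i\in I$ and $a\in A$, because
$A$ is simple. Applying $p$ gives $\mathbf 1\in I$.
\end{proof}

\subsection{Reduction along one row}

We perform the reduction one matrix row at a time, in analogy with the derivatives of Bernstein
and Zelevinsky. Fix $1\le r<n$ and put
\[
s=r+1,\qquad \mathfrak p_r=\operatorname{span}\{E_{ij}\mid i\ge r,\ j>r\},\qquad P_j=E_{rj}.
\]
Let $(B,d)$ be a complex of smooth modules over the $\mathfrak p_r$--currents. Assume that the
zero modes of the $E_{ii}$ act semisimply with integer eigenvalues, and that all other non-negative
modes of the $E_{ij}$ act locally nilpotently. Take ghosts $b_j,c_j$ for $s\le j\le n$, of degrees
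$-1$ and $1$, and define
\[
\Phi_r(B)=\big(B\otimes\cF(n-r),\ d+(Q-c_s)_{(0)}\big),\qquad Q=\sum_jc_jP_j .
\]
The currents $\widehat E_{ij}=E_{ij}+\NO{c_ib_j}$ with $i,j>r$ commute with $d$ and $Q$. For $j>s$
they also commute with $c_s$. They make $\Phi_r(B)$ a complex of the same kind for
$\mathfrak p_{r+1}$.

Let $\cB_r=\Pi\otimes\cS^{\otimes(n-s)}$, with generators $\beta_j,\gamma_j$ for $s\le j\le n$
and with $x_r=(\gamma_s)_{(-1)}$ inverted.

\begin{lemma}\label{row}
There is a natural degree-preserving map $\iota_r\colon H(B)\to H(\Phi_rB)\otimes\cB_r$ with
the following properties.
\begin{itemize}
\item[(a)] If $B$ is a differential graded vertex algebra containing the currents, then $\iota_r$
is a homomorphism. It is likewise compatible with module structures and with $\partial$.
\item[(b)] It intertwines the modes of $P_s$ with those of $\gamma_s$.
\item[(c)] For every $y\in H(\Phi_rB)\otimes\cB_r$, the vector $x_r^{\,p}y$ lies in the image of
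$\iota_r$ for large $p$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\cF=\cF(n-r)$ and $\cB^0=\cS^{\otimes(n-r)}\subset\cB_r$. Consider
\[
\delta_0=-\Big(\sum_jc_j\gamma_j\Big)_{(0)},\qquad
\delta_1=\Big(\sum_jc_j(P_j-\gamma_j)\Big)_{(0)} .
\]
The Koszul complex $(\cF\otimes\cB^0,\delta_0)$ has cohomology $\C$. The zero mode of
$\sum P_j\beta_j$ is a sum of commuting locally nilpotent operators, and only finitely many of them
act non-trivially on a given vector. Hence $\exp(-(\sum P_j\beta_j)_{(0)})$ is an automorphism. It
commutes with $d$, fixes $c_j$ and $P_j$, and sends $\gamma_j$ to $\gamma_j-P_j$. So it carries
$\delta_0$ to $\delta_1$, and gives
\begin{equation}\label{quartet}
H(B)\cong H(B\otimes\cF\otimes\cB^0,\ d+\delta_1).
\end{equation}

Next we construct an automorphism $\sigma$ of $B\otimes\cF\otimes\cB_r$ which commutes with $d$,
fixes $Q$ and all $\gamma_j$, and sends $\sum c_j\gamma_j$ to $c_s$. Write $x=x_r$ and
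$J=\widehat E_{ss}$. Adjoining $\log x$ to $\C[x^{\pm1}]$ gives a vertex algebra containing $\Pi$
\cite{MSV}. It has a field $\varphi(z)=\log\gamma_s(z)=\sum\varphi_jz^{-j}$, defined by Taylor
expansion around $x$. We have
\[
(\varphi J)_{(0)}=J_0\log x+D,\qquad
D=(\varphi_0-\log x)J_0+\sum_{j\ne0}\varphi_{-j}J_j .
\]
The operator $D$ does not involve $\log x$, and it commutes with $J_0$ and $x$. The operators
$\varphi_0-\log x$ and $\varphi_j$, $j>0$, lower the degree in $\beta_s$. The remaining part
$\sum_{j>0}\varphi_{-j}J_j$ does not raise this degree and is locally nilpotent. Hence $D$ is
locally nilpotent.

For a formal variable $t$, the operator $\exp(t(\varphi J)_{(0)})=x^{tJ_0}e^{tD}$ preserves all
products. On eigenvectors of $J_0$ this is a polynomial identity in $t$, once the common power of
$x^t$ is cancelled. So we may put $t=-1$. The resulting automorphism $\sigma_1=x^{-J_0}e^{-D}$ sends
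$c_s$ to $\gamma_s^{-1}c_s$ and fixes the other $c_j$. The automorphism
\[
\sigma_2=\exp\Big(-\Big(\sum_{j>s}\gamma_j\widehat E_{js}\Big)_{(0)}\Big)
\]
is well defined by the same argument as for $\sum P_j\beta_j$. It sends $c_s$ to
$c_s-\sum_{j>s}\gamma_jc_j$ and fixes the other $c_j$. Both automorphisms commute with $d$ and fix
$Q$ and the $\gamma_j$. Thus $\sigma=\sigma_2\sigma_1$ has the required properties, and it carries
$\delta_1$ to $(Q-c_s)_{(0)}$.

Define $\iota_r$ as \eqref{quartet}, followed by the inclusion $\cB^0\subset\cB_r$ and by $\sigma$.
All operators used are built from modes of the currents and of free fields. This gives naturality
and (a). Assertion (b) holds because $P_s-\gamma_s=\delta_1b_s$. For (c), represent $y$ by a cocycle.
Then $x^p\sigma^{-1}y$ is a cocycle in $B\otimes\cF\otimes\cB^0$ for large $p$, and \eqref{quartet}
applies.
\end{proof}

\subsection{The reduction $H_m$}

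Let $X$ be a KL module and $1\le m\le n$. Put
\[
C_1(X)=X,\qquad C_{r+1}(X)=\Phi_r(C_r(X)),\qquad H_m(X)=H(C_m(X)).
\]
Write $b_{ij},c_{ij}$ for the ghosts of row $i$. The differential of $C_m(X)$ is the zero mode of
\begin{equation}\label{BRST}
\sum c_{ij}(E_{ij}-\delta_{j,i+1})+\sum c_{jl}c_{ij}b_{il},
\end{equation}
where the sums run over all terms whose ghosts are present. This is the complex of \cite{KRW} for a
nilpotent element $f_m$ of type $[m,1^{n-m}]$ and the even good grading defined by
$h=\operatorname{diag}(m-1,\dots,1,0,\dots,0)$.

The corrected currents $E_{ij}$ with $i,j>m$ are called \emph{residual}. They make $H_m(X)$ a KL
module for $\gl_{n-m}$ at shifted level $\kappa-1$. (We shall have $\kappa>1$ whenever $m<n$.) If $X$
has a grading $\Delta_0$ in which the currents have weight one, we give $b_{ij}$ and $c_{ij}$ weights
$1$ and $0$. Then $H_m(X)$ is graded by $\Delta=\Delta_0-h$, where $h$ also acts on the ghosts.

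Composing the maps $\iota_r$ gives
\[
\iota\colon X\to H_m(X)\otimes\cB,\qquad \cB=\cB_1\otimes\dots\otimes\cB_{m-1}.
\]

\begin{proposition}\label{hook}
Let $X$ be a KL module.
\begin{itemize}
\item[(a)] $H_m(X)$ is concentrated in degree zero. Hence $H_m$ is exact.
\item[(b)] If $X$ is a simple vertex algebra containing the currents, then $H_m(X)$ is simple or
zero. The same holds for a simple module over a KL vertex algebra.
\item[(c)] Every non-zero $\sV^n_\kappa$--submodule of $H_m(X)\otimes\cB$ meets $\iota(X)$
non-trivially.
\end{itemize}
Assertions (a) and (b) also hold for $\Phi_{m-1}\cdots\Phi_r(B)$ when $H(B)$ is concentrated in
degree zero.
\end{proposition}

\begin{proof}
It suffices to prove (a) and (b) for one row. Since $x_r$ is invertible, (a) follows from Lemma
\ref{row}(c). Let $I$ be a non-zero ideal or submodule of $H(\Phi_rB)$. By Lemma \ref{row}(c), the
preimage of $I\otimes\cB_r$ in $H(B)$ is non-zero. If $H(B)$ is simple, the preimage is everything.
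A second use of Lemma \ref{row}(c) gives $I=H(\Phi_rB)$.

For (c), let $Y_r$ be the image of $H_r(X)\otimes\cB_1\otimes\dots\otimes\cB_{r-1}$ in
$H_m(X)\otimes\cB$. Then $\iota(X)=Y_1\subset\dots\subset Y_m=H_m(X)\otimes\cB$. Let $\gamma^{(r)}$ be
the invertible generator of $\cB_r$. By Lemma \ref{row}(b) and (c), there are $a_r\in\sV^n_\kappa$
and integers $p_j\ge0$ with
\[
\iota(a_r)=\mathbf 1\otimes\gamma^{(r)}\prod_{j<r}(\gamma^{(j)})^{p_j}.
\]
So $(a_r)_{(-1)}$ acts as $x_r\prod x_j^{p_j}$ plus a commuting locally nilpotent operator. Both
summands preserve $Y_r$ and $Y_{r+1}$. Therefore $(a_r)_{(-1)}$ is injective, and it is locally
nilpotent on $Y_{r+1}/Y_r$. Applying high powers of these operators for $r=m-1,\dots,1$ takes any
non-zero vector to a non-zero vector of $Y_1$.
\end{proof}

\begin{remark}
Assertion (a) is known \cite{Ar15}, and so is (b) for admissible affine vertex algebras \cite{AvE}.
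For $\fsl_2$ and $\fsl_3$, ordinary modules were identified with the integrable part of a
$\cW$--module tensored with free fields in \cite{A19,ACG}. Assertion (c) will let us use the same
description in any rank.
\end{remark}

\subsection{Tensoring with free fermions}

Let $A$ be a vertex algebra with two commuting sets of currents, for $\gl_n$ and $\gl_{n'}$, which is
a KL module for both. We allow $n'=0$. A \emph{fermion algebra for $A$} is a finite tensor product
$F$ of copies of $\cF(n)$, copies of $\cF(n')$, and pairs of fermions on which the currents act
trivially. The currents of $A\otimes F$ are the sums of those of the two factors. The generators of
$F$ have $\Delta_0$--weight $\frac12$.

The next result is the Urod isomorphism of \cite{ACF}. We need it to respect the residual currents,
so we give a proof. The idea of splitting a filtration by a lifted Cartan current is taken from that
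paper.

\begin{proposition}\label{urod}
Assume that $A$ is simple. Assume also that $H_m(A)$ is non-zero, and that its $\Delta$--weight spaces
are finite-dimensional, with weights in $\frac12\Z$ and bounded below. Then
\[
H_m(A\otimes F)\cong H_m(A)\otimes F .
\]
The isomorphism respects the residual $\gl_{n-m}$--currents and the $\gl_{n'}$--currents.
\end{proposition}

\begin{proof}
For $1\le r\le m$ let $A_r$ be the cohomology of $\Phi_{m-1}\cdots\Phi_r(C_r(A)\otimes F)$, where
$\mathfrak p_r$ acts on both factors. Then $A_1=H_m(A\otimes F)$ and $A_m=H_m(A)\otimes F$. Each $A_r$
is simple or zero by Proposition \ref{hook}. The $\Delta$--weight spaces of $A_m$ are
finite-dimensional. We prove $A_r\cong A_{r+1}$, as graded algebras with currents, by descending
induction on $r$.

Let $e\in F$ be the current of $E_{rr}$, and let $F^{\ge p}$ be the sum of the eigenspaces of
$e_{(0)}$ with eigenvalue at least $p$. These spaces are stable under the $\mathfrak p_r$--currents,
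and the currents of row $r$ act trivially on $F^{\ge p}/F^{\ge p+1}$. By Proposition \ref{hook}(a) we
get an exhaustive multiplicative filtration $A_r^{\ge p}$ of $A_r$, whose associated graded algebra is
$A_{r+1}$. The intersection of all $A_r^{\ge p}$ is a proper ideal, so it is zero. The filtration is
therefore finite on each $\Delta$--weight space.

The element $e$ defines a class of weight one in $A_{r+1}$, whose zero mode is the grading operator
$p$. This class commutes with the residual currents and with the $\gl_{n'}$--currents. By Lemma
\ref{inv} it has a lift $\tilde e\in A_r^{\ge0}$ of weight one which commutes with them too. The
derivation $\tilde e_{(0)}$ acts by $p$ on the $p$-th graded piece. Its eigenspaces split the
filtration, so $A_r\cong A_{r+1}$. The currents are killed by $\tilde e_{(0)}$, and hence correspond to
their classes in $A_{r+1}$.
\end{proof}

\section{The vertex algebra $\cE_v(N,M)$}\label{sec-E}

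\subsection{Admissible level}

Let $\kappa=u/v$ with $\gcd(u,v)=1$ and $u\ge n$. Put
\[
P^n_u=\{\lambda\in\Z^n\mid\lambda_1\ge\dots\ge\lambda_n,\ \lambda_1-\lambda_n\le u-n\}.
\]
By \cite{Ar16}, every KL module over $\sL^n_\kappa$ is a direct sum of modules $\sL_\kappa(\lambda)$
with $\lambda\in P^n_u$.

If $v\ge n$, then $\sW^n_\kappa=H_n(\sL^n_\kappa)$ is the tensor product of $\cW_n(u,v)$ and a
Heisenberg algebra. The modules $\sW_\kappa(\lambda)=H_n(\sL_\kappa(\lambda))$, $\lambda\in P_u^n$, are
non-zero and irreducible \cite{FKW,Ar07}. The automorphism $\theta$ acts on $\sW^n_\kappa$ and exchanges
$\sW_\kappa(\lambda)$ with the module of the dual weight.

\begin{theorem}[{\cite[Main Theorems 1 and 3]{ACL}}]\label{coset}
For $\lambda\in P^n_u$ we have
\[
\sL_\kappa(\lambda)\otimes\cF(n)\cong\bigoplus_{\nu\in P^n_{u+v}}
\sL_{\kappa+1}(\nu)\otimes\sC_\kappa(\lambda,\nu).
\]
Here $\sC_\kappa(\lambda,\nu)$ is a non-zero irreducible module, of parity $|\nu|-|\lambda|$, over the
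commutant $\sC_\kappa(0,0)$. Moreover:
\begin{itemize}
\item[(a)] there is an isomorphism $\sC_\kappa(0,0)\cong\sW^n_{u/(u+v)}$ under which
$\sC_\kappa(\lambda,0)\cong\sW_{u/(u+v)}(\lambda)$ for all $\lambda$;
\item[(b)] there is an isomorphism $\sC_\kappa(0,0)\cong\sW^n_{(u+v)/u}$ under which
$\sC_\kappa(0,\nu)\cong\sW_{(u+v)/u}(\nu)$ for all $\nu$.
\end{itemize}
\end{theorem}

In \cite{ACL} this is stated for $\fsl_n$, and (b) is obtained from it by Feigin--Frenkel duality
\cite{FF91}. To pass to $\gl_n$, decompose $\cF(n)$ over $L_1(\fsl_n)$ and its Heisenberg commutant.
The Heisenberg factor of the coset contributes $|\lambda|^2(u+v)/2un$ to the conformal weight in (a),
and $|\nu|^2u/2(u+v)n$ in (b), as required. The module isomorphisms commute with $\partial=L_{-1}$.

\subsection{Definition and decomposition}

Let $N,M\ge0$, let $u=N+M\ge1$ be coprime to $v$, and put $\kappa=u/v$. This is a boundary admissible
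level for $\gl_u$. Let $\mathfrak n$ be the abelian subalgebra spanned by the $E_{ij}$ with
$i\le N<j$. Define
\[
K_v(N,M)=\Big(\sL^u_\kappa\otimes\cF(NM),\ \Big(\sum_{i\le N<j}c_{ij}E_{ij}\Big)_{(0)}\Big),
\qquad \cE_v(N,M)=H(K_v(N,M)).
\]
The currents of $\gl_N\oplus\gl_M$, corrected by ghost bilinears, are closed. They form two commuting
sets, both of shifted level $\kappa$. If $NM=0$, then $\cE_v(N,M)=\sL^u_\kappa$. The automorphism
$\theta$ of $\gl_u$ induces
\begin{equation}\label{sym}
\cE_v(N,M)\cong\cE_v(M,N),
\end{equation}
which matches the currents up to $\theta$.

Let $Y(N,M)$ be the set of $(\lambda,\mu)\in P^N_u\times P^M_u$ such that $|\lambda|+|\mu|=0$ and the
entries of $(\lambda,\mu)+(u-1,\dots,1,0)$ are distinct modulo $u$. This set does not depend on $v$.
If $NM\neq0$, it is the graph of a bijection $P^N_u\to P^M_u$. Indeed, $\lambda$ determines the
residues of the last $M$ entries, and $|\mu|$ then determines $\mu$. If $NM=0$, it has one element.

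The pairs in $Y(N,M)$ are the weights in the dot orbit of the vacuum weight, under its integral Weyl
group, which are dominant for the affine Levi subalgebra. Arakawa's semi-infinite Borel--Weil--Bott
theorem (\cite[Section 7]{Ar14}, \cite[Appendix]{Ar16}) says that the cohomology is the direct sum of
the corresponding irreducible modules, each placed in the degree given by the semi-infinite length.
Thus
\begin{equation}\label{dec}
\cE_v(N,M)=\bigoplus_{(\lambda,\mu)\in Y(N,M)}U_\lambda,\qquad
U_\lambda=\sL_\kappa(\lambda)\otimes\sL_\kappa(\mu).
\end{equation}
We call the $U_\lambda$ \emph{sectors}, and put $U=U_0=\sL^N_\kappa\otimes\sL^M_\kappa$. Moving a box
from $\mu$ to $\lambda$ is a reflection, so $U_\lambda$ has parity $|\lambda|$.

The complex has a closed conformal vector $\omega$ whose grading is $\Delta_0$. Let $\omega_U$ be the
Sugawara vector of $U$. For a suitable current $z$ in the centre of $\gl_N\oplus\gl_M$, the vector
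$\omega-\omega_U-\partial z$ commutes with all currents. By \eqref{dec} it vanishes. So $\partial$ is the
Sugawara operator $L_{-1}$, and $\Delta_0-L_0$ is a linear function of $|\lambda|$.

For $v=1$ the algebra $\sL^u_u$ is a Heisenberg algebra and the differential is zero. Hence
\begin{equation}\label{base}
\cE_1(N,M)=\sL^u_u\otimes\cF(NM)\subset\cF(NM+1).
\end{equation}
The lowest $L_0$--weight of $U_\lambda$ is $vh_\lambda$, where $h_\lambda$ is its value for $v=1$. In
\eqref{base} the fermions have $L_0$--weight $\frac12$, so
\begin{equation}\label{weights}
h_\lambda\in\tfrac12|\lambda|+\Z,\qquad 2h_\lambda\ge\big||\lambda|\big|,\qquad
h_\lambda>0\ \text{ for }\lambda\ne0 .
\end{equation}
For $NM\ne0$ let $G^+$ and $G^-$ be the top components of $U_{\varepsilon_1}$ and
$U_{-\varepsilon_N}$. They are dual bifundamental representations. They are odd and have $L_0$--weight
$v/2$.

\subsection{The character}

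Write $(a;q)=\prod_{j\ge0}(1-aq^j)$. We take supercharacters with respect to $\Delta_0$ and the two
tori, with variables $q$, $x_i$ and $y_j$. Put
\[
R(x)=\prod_{i,i'}\frac{(q^vx_i/x_{i'};q^v)}{(qx_i/x_{i'};q)} .
\]
By \cite[Remark 1]{KW17}, the character of $\sL^u_{u/v}$ is $R(x,y)/(q^v;q^v)$. Multiplying by the
supercharacter of the ghosts gives
\begin{equation}\label{char}
\sch\cE_v(N,M)=\frac{R(x)R(y)}{(q^v;q^v)}\prod_{i,j}(y_j/x_i;q^v)\,(q^vx_i/y_j;q^v).
\end{equation}

\section{Hook-type reduction of $\cE_v(N,M)$}\label{sec-rank}

In this section $u=N+M\ge1$ is coprime to $v$, and $\kappa=(u+v)/v$.

\begin{theorem}\label{rank}
We have:
\begin{itemize}
\item[(a)] $\cE_v(N,M)$ is simple. If $NM\neq0$, it is generated by the currents and $G^\pm$.
\item[(b)] Reduction with respect to $\gl_{N+v}$ gives an isomorphism
\[
H_v\big(\cE_v(N+v,M)\big)\cong\cE_v(N,M)\otimes\cF(M),
\]
which respects the gradings and the currents of $\gl_N$ and $\gl_M$.
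\end{itemize}
\end{theorem}

Compare the multiplicity spaces of $\sL_\kappa(\mu)$ in (b), and then take invariants of the residual
currents. This gives the following statement.

\begin{corollary}\label{cor-rank}
Let $M\ge1$ and $(\lambda,\mu)\in Y(N+v,M)$. The invariants of the residual currents in
$H_v(\sL_\kappa(\lambda))$ are isomorphic to the multiplicity space $\sC_{\kappa-1}(0,\mu)$ for
$\gl_M$. For $\lambda=0$ this is an isomorphism of vertex algebras. In general it is an isomorphism of
modules which commutes with $\partial$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{rank}]
\emph{Step 1: the two sides of (b) have the same supercharacter.}
Label the variables of $\gl_{N+v}$ as $t_1,\dots,t_v,x_1,\dots,x_N$. By \cite{KRW,KW04}, the algebra
$H_v(\sV^{N+v}_\kappa)$ is freely generated by
\begin{itemize}
\item the residual currents;
\item $\gl_N$--invariant vectors of weights $1,\dots,v$;
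\item a dual standard representation of weight $1$, and a standard representation of weight $v$.
\end{itemize}
The Euler--Poincar\'e formula of \cite{KRW} computes $\ch H_v(\sL_\kappa(\lambda))$ as follows. Multiply
$\ch\sL_\kappa(\lambda)$ by the denominator $\prod(qz/z';q)$, where $z$ and $z'$ run over the $N+v$
variables. Put $t_i=q^{i-v}$. Then divide by
\begin{equation}\label{Wden}
\prod_{i=1}^v(q^i;q)\ \prod_{a,a'}(qx_a/x_{a'};q)\ \prod_a(q/x_a;q)(q^vx_a;q).
\end{equation}
We may sum this over all sectors, since conformal weights grow quadratically in the highest weight and
the substitution changes them linearly. So we apply it to \eqref{char}, using
\[
\prod_{i=1}^v(q^vt_i/z;q^v)=(q/z;q),\qquad \prod_{i=1}^v(z/t_i;q^v)=(z;q).
\]
The factors of the numerator which involve only the $t_i$ give the first product in \eqref{Wden}. Those
which involve $t_i$ and $x_a$ give the third. Those which involve $t_i$ and $y_j$ give
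$\prod_j(y_j;q)(q/y_j;q)=\sch\cF(M)$. What remains, after division by the second product, is
$\sch\cE_v(N,M)$.

\emph{Step 2: the case $M=0$.}
By Step 1, $H_v(\sL^{u+v}_\kappa)$ has the character of $\sL^u_{\kappa-1}$. Its residual currents
generate a non-zero quotient of $\sV^u_{\kappa-1}$. Hence
\begin{equation}\label{collapse}
H_v(\sL^{u+v}_\kappa)=\sL^u_{\kappa-1}.
\end{equation}
This proves the theorem for $M=0$. From now on $M\ge1$.

\emph{Step 3: a homomorphism $\Psi$ from the left side of (b) to the right side.}
Put $K=K_v(N+v,M)$, with differential $d_K$. Let $\mathcal C=C_v(K)$ be the total complex. Its
differential has the form \eqref{BRST}. The ghosts are those of the rows $1,\dots,v-1$ of $\gl_{u+v}$,
together with those of the abelian algebra
\[
\mathfrak a=\operatorname{span}\{E_{ij}\mid v\le i\le v+N<j\}.
\]

Let $Z$ and $Z'$ be the kernel and image of $d_K$ in $K$. The inclusion $C_v(Z)\subset\mathcal C$ gives a
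homomorphism $H_v(Z)\to H(\mathcal C)$. Since $H_v$ is exact, $H_v(K)\to H_v(Z')$ is onto. So every class
in $H_v(Z')$ is represented by $d_Ky$, with $y$ closed for the differential of $C_v$. Such a class
vanishes in $H(\mathcal C)$. By exactness again we obtain a homomorphism
\begin{equation}\label{psi1}
H_v(Z/Z')=H_v(\cE_v(N+v,M))\longrightarrow H(\mathcal C).
\end{equation}

On the other hand, let $C=C_v(\sL^{u+v}_\kappa)$, with differential $d_C$. Regrouping the terms of
\eqref{BRST} shows that $\mathcal C=C\otimes\cF((N+1)M)$ is the BRST complex for the corrected
$\mathfrak a$--currents of $C$. Let $C'\subset C$ be the subalgebra consisting of the negative degrees and
the cocycles of degree zero. It contains these currents. By Proposition \ref{hook}(a), $C/C'$ is acyclic,
and it lies in non-negative degrees.

It follows that $(C/C')\otimes\cF((N+1)M)$ is acyclic. Indeed, the component of a cocycle of highest
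$C$--degree is $d_C$--exact, so it can be removed by subtracting a coboundary, and this process
terminates. Hence $C'\otimes\cF((N+1)M)$ computes $H(\mathcal C)$.

Now apply the homomorphism $C'\to H(C)=\sL^u_{\kappa-1}$ given by \eqref{collapse}. The currents $E_{ij}$
of $\mathfrak a$ with $i>v$ go to the corresponding currents of $\gl_u$. The currents $E_{vj}$ go to zero,
because their $\gl_u$--weights are not in the root lattice. The $M$ ghost pairs of row $v$ therefore
decouple, and we get
\begin{equation}\label{psi2}
H(\mathcal C)\longrightarrow H\big(K_v(N,M)\otimes\cF(M)\big)=\cE_v(N,M)\otimes\cF(M).
\end{equation}
Let $\Psi$ be the composite of \eqref{psi1} and \eqref{psi2}. By construction it respects the gradings and
the currents.

\emph{Step 4: the commutant of $\gl_M$.}
By \eqref{dec} and Theorem \ref{coset}, the source and target of $\Psi$ decompose under $\gl_M$ as
\[
\bigoplus_{(\lambda,\mu)\in Y(N+v,M)}H_v(\sL_\kappa(\lambda))\otimes\sL_\kappa(\mu)
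\qquad\text{and}\qquad\bigoplus_\mu X_\mu\otimes\sL_\kappa(\mu),
\]
where
\[
X_\mu=\bigoplus_{(\lambda',\mu')\in Y(N,M)}\sL_{\kappa-1}(\lambda')\otimes\sC_{\kappa-1}(\mu',\mu).
\]
On both sides the summand of $\mu$ has parity $|\mu|$. The numerators of the characters
$\ch\sL_\kappa(\mu)$ involve disjoint sets of Schur functions. So Step 1 gives
\begin{equation}\label{mult}
\ch H_v(\sL_\kappa(\lambda))=\ch X_\mu .
\end{equation}
The algebra $H_v(\sL^{N+v}_\kappa)$ is simple by Proposition \ref{hook}(b), so $\Psi$ is injective on it.
By \eqref{mult}, $\Psi$ maps it isomorphically onto $X_0$. In particular $X_0$ is simple.

\emph{Step 5: proof of (a).}
We may assume $N\ge1$. All the spaces $\sC_{\kappa-1}(\mu',0)$ are non-zero. So
$U_{\lambda'}\otimes\cF(M)$ meets $X_0$ non-trivially for every sector $U_{\lambda'}$. A non-zero ideal $I$
of $\cE_v(N,M)$ contains a sector. Then $(I\otimes\cF(M))\cap X_0$ is a non-zero ideal of $X_0$, and
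$\mathbf 1\in I$.

Let $E'$ be the subalgebra generated by the currents and $G^\pm$. It is a sum of sectors, so it suffices to
show that $X_0\subset E'\otimes\cF(M)$. We use induction on the weight. The algebra $X_0$ is a quotient of
$H_v(\sV^{N+v}_\kappa)$, so it is strongly generated by the vectors listed in Step 1. It is also a
semisimple $\sL^N_{\kappa-1}$--module. Thus each generator other than a current is the sum of a primary
vector and of current descendants of vectors of lower weight. The primary vector has trivial, standard or
dual standard type. It therefore lies in $U_{\lambda'}\otimes\cF(M)$ with
$\lambda'\in\{0,\varepsilon_1,-\varepsilon_N\}$. This completes the induction.

\emph{Step 6: proof of (b).}
Steps 1--5 apply to all $N$ and $M$, so $\cE_v(N+v,M)$ is simple. Its reduction is then simple, and $\Psi$
is injective. By \eqref{mult} it is bijective.
\end{proof}

\section{Principal reduction of $\cE_v(N,M)$}\label{sec-den}

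In this section $u=N+M$ and $\kappa=u/v$.

\subsection{Uniqueness of the extension}

\begin{lemma}\label{unique}
Let $E$ be a simple vertex algebra containing $U$, on which $\partial$ is the Sugawara operator $L_{-1}$ of
$U$. Assume that $E\cong\cE_v(N,M)$ as $U$--modules, with the same parities. Then there is an isomorphism of
vertex algebras $E\cong\cE_v(N,M)$ which is the identity on $U$.
\end{lemma}

\begin{proof}
We may assume $NM\ne0$. Grade $E$ by $L_0$, and call $|\lambda|$ the charge of $U_\lambda$. For $j\ge0$, the
$j$-th product of two vectors of $G^+\oplus G^-$ has weight less than $v$. By \eqref{weights}, every sector of
charge $\pm2$, and every sector of charge $0$ other than $U$, has lowest weight at least $v$. Hence
\[
G^\pm_{(j)}G^\pm=0,\qquad G^+_{(j)}G^-\subset U\qquad(j\ge0).
\]
The product $G^+_{(v-1)}G^-\subset\C\mathbf 1$ is an invariant pairing, so it is unique up to a scalar. It
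determines the products with $0\le j<v-1$. Indeed, for a current $x$ and $l>0$ we have
\[
x_{(l)}\big(g^+_{(j)}g^-\big)=(x_{(0)}g^+)_{(j+l)}g^-,
\]
and a vector of positive weight in the simple algebra $U$ is determined by its images under the positive
modes.

The pairing is non-zero. Since $E$ is simple, the product of some sector with $U_{-\varepsilon_N}$ has a
non-zero component in $U$. As $U$ is self-dual, that sector is contragredient to $U_{-\varepsilon_N}$, so it is
$U_{\varepsilon_1}$. The resulting pairing is non-degenerate on the top components.

All this also applies to $\cE_v(N,M)$. After rescaling $G^+$, the currents and $G^\pm$ have the same singular
operator products in both algebras. Let $E''\subset E\times\cE_v(N,M)$ be the subalgebra generated by the
diagonal copies of these fields. They generate it strongly, so its weight zero space is
$\C(\mathbf 1,\mathbf 1)$. By Theorem \ref{rank}(a), $E''$ maps onto $\cE_v(N,M)$. The kernel of $E''\to E$ maps
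to an ideal which does not contain $\mathbf 1$, so this kernel is zero. Thus a subalgebra of $E$ maps
$U$--linearly onto $\cE_v(N,M)$. Since every sector occurs once in $E$, the subalgebra is $E$ and the map is
bijective.
\end{proof}

For $N,M\le v$ we reduce principally with respect to both sets of currents, omitting a set of rank zero. This
gives
\[
\cD_v(N,M)=H_MH_N\big(\cE_v(N,M)\big)=\bigoplus_{(\lambda,\mu)\in Y(N,M)}
\sW_\kappa(\lambda)\otimes\sW_\kappa(\mu).
\]
It is an extension of $W=\sW^N_\kappa\otimes\sW^M_\kappa$. Its lowest weight vectors need not have positive
weight, so the proof of Lemma \ref{unique} does not apply to it. We use inverse reduction instead.

\begin{proposition}\label{recog}
Let $T$ be a simple vertex algebra containing $W$. Assume that there is an isomorphism of $W$--modules
$T\cong\cD_v(N,M)$ which preserves parity and commutes with $\partial$. Then $T\cong\cD_v(N,M)$ as vertex
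algebras.
\end{proposition}

\begin{proof}
Identify $T$ with $\cD=\cD_v(N,M)$ as a $W$--module, keeping $W$ fixed. Let $\cB$ be the tensor product of the
free field algebras for the two reductions. Then $\iota$ embeds $\cE_v(N,M)$ in $\cD\otimes\cB$, sector by
sector. Let $E$ be its image. The space $\cD\otimes\cB=T\otimes\cB$ carries two vertex algebra structures, and
$U\subset W\otimes\cB$ acts in the same way in both.

The KL vectors of this space form a semisimple $U$--module. By Proposition \ref{hook}(c), applied to each set of
currents, this module is $E$. Hence $E$ is also a subalgebra of $T\otimes\cB$. Denote it by $E_T$. Since $\iota$
commutes with $\partial$, the translation operator of $E_T$ is the Sugawara operator $L_{-1}$.

The component of either product between three sectors is an intertwining operator among irreducible
$W\otimes\cB$--modules. Such an operator is zero as soon as it vanishes on one pair of non-zero vectors
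\cite[Proposition 11.9]{DL}. So if a sum of sectors is an ideal of $E_T$, then the corresponding sum is an ideal
of $T$. Therefore $E_T$ is simple.

By Lemma \ref{unique} there is a $U$--linear isomorphism $\cE_v(N,M)\cong E_T$. On each sector it is a scalar
multiple of $\iota$. We rescale the identification $T=\cD$ by these scalars. Then the two products agree on $E$.
By \cite[Proposition 11.9]{DL}, applied to their difference, they agree everywhere.
\end{proof}

\subsection{Lowering the denominator}

\begin{theorem}\label{den}
Assume that $v\ge2$ and $N,M<v$. Put $w=|u-v|$, so that $1\le w<v$. Then $\cD_v(N,M)$ is isomorphic to the
commutant of the currents in
\begin{itemize}
\item[(a)] $\cE_w(N,M)\otimes F$, if $u<v$;
\item[(b)] $\cE_w(N-w,M-w)\otimes F$, if $u>v$.
\end{itemize}
In each case $F$ is a suitable fermion algebra.
\end{theorem}

\begin{proof}
In both cases the commutant $T$ is simple, by Theorem \ref{rank}(a) and Lemma \ref{inv}. It remains to check the
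hypothesis of Proposition \ref{recog}.

(a) Take $F=\cF(N)\otimes\cF(M)$. By \eqref{dec} and Theorem \ref{coset}(a),
\[
T=\bigoplus_{(\lambda,\mu)\in Y(N,M)}\sC_{u/w}(\lambda,0)\otimes\sC_{u/w}(\mu,0)
\cong\bigoplus_{(\lambda,\mu)\in Y(N,M)}\sW_{u/v}(\lambda)\otimes\sW_{u/v}(\mu).
\]
The summand of $\lambda$ has parity $|\lambda|+|\lambda|+|\mu|\equiv|\lambda|$, and $\partial$ acts as $L_{-1}$ of
the two cosets.

(b) Here $N-w=v-M\ge1$ and $M-w=v-N\ge1$. Let $H_w^\theta$ denote reduction with respect to the $\gl_M$--currents
twisted by $\theta$. We apply Theorem \ref{rank}(b), then Proposition \ref{urod}, and then Theorem \ref{rank}(b)
through the symmetry \eqref{sym}:
\begin{align*}
H^\theta_wH_w\big(\cE_w(N,M)\big)&\cong H_w^\theta\big(\cE_w(N-w,M)\otimes\cF(M)\big)\\
&\cong H_w^\theta\big(\cE_w(N-w,M)\big)\otimes\cF(M)\\
&\cong\cE_w(N-w,M-w)\otimes\cF(N-w)\otimes\cF(M).
\end{align*}
These isomorphisms respect the residual currents up to $\theta$. We take $F=\cF(N-w)\otimes\cF(M)$ and compute $T$
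on the left side, which is
\[
\bigoplus_{(\lambda,\mu)\in Y(N,M)}H_w(\sL_{u/w}(\lambda))\otimes H^\theta_w(\sL_{u/w}(\mu)).
\]
By Corollary \ref{cor-rank} and Theorem \ref{coset}(b), the invariants in the first factor are
$\sC_{v/w}(0,\mu)\cong\sW_{u/v}(\mu)$. In the same way the invariants in the second factor are
$\sW_{u/v}(\lambda)$, where the twist by $\theta$ is absorbed into the identification with $\sW^N_{u/v}$. These
identifications commute with $\partial$, and the summand of $\lambda$ has parity $|\lambda|$.
\end{proof}

\section{Realization of $L_k(\fsl_N)$ and its $\cW$--algebras}\label{sec-main}

Let $F$ be a fermion algebra for $\cE_v(N,M)$. Choose one of the two sets of currents of $\cE_v(N,M)\otimes F$, of
rank $n>0$, and possibly twist it by $\theta$. Apply $H_{\min(v,n)}$, and replace that set by its residual currents.
Repeat until both ranks are zero. We call the result a \emph{complete reduction}.

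\begin{proposition}\label{euclid}
For all $N,M,v$ and $F$, some complete reduction of $\cE_v(N,M)\otimes F$ admits a homomorphism to $\cF(n)$ for some
$n$.
\end{proposition}

\begin{proof}
We use induction on $v$, and for fixed $v$ on $u=N+M$. For $v=1$ the reductions do not change the algebra, and the
claim is \eqref{base}. Let $v\ge2$. Then $u\ne v$.

Suppose that $N\ge v$. By Theorem \ref{rank} and Proposition \ref{urod},
\[
H_v\big(\cE_v(N,M)\otimes F\big)\cong\cE_v(N-v,M)\otimes\cF(M)\otimes F,
\]
compatibly with the currents. The induction hypothesis applies to the right side. The case $M\ge v$ follows by
\eqref{sym}.

Suppose that $N,M<v$. After one or both principal reductions of $\cE_v(N,M)$, each sector has finite-dimensional
weight spaces. Its lowest weight is a positive definite quadratic form in $(\lambda,\mu)$ plus a linear term. So
Proposition \ref{urod} applies to each of the two reductions, and $\cD_v(N,M)\otimes F$ is a complete reduction of
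$\cE_v(N,M)\otimes F$.

By Theorem \ref{den}, $\cD_v(N,M)$ is the commutant of the currents in some $\cE_w(N',M')\otimes F'$ with $w<v$. A
vector which commutes with the currents is a cocycle for every reduction, and its class commutes with the residual
currents. Hence $\cD_v(N,M)$ maps to every complete reduction of $\cE_w(N',M')\otimes F'$. The induction hypothesis
finishes the proof.
\end{proof}

Let $\mathbb O_m$ be the orbit of type $[m,1^{N-m}]$ in $\fsl_N$. Let $\cW_k(\fsl_N,f_m)$ be the corresponding simple
$\cW$--algebra, so that $\cW_k(\fsl_N,f_1)=L_k(\fsl_N)$.

\begin{theorem}\label{main}
Let $N\ge2$, let $k=-N+u/v$ be admissible, and let $1\le m\le\min(v,N)$. Put
\[
b=N-\lceil N/v\rceil-(m-1),\qquad a=\tfrac12(\dim\mathbb O_k-\dim\mathbb O_m)-b .
\]
Then for some $n$ there is an embedding of vertex algebras
\[
\cW_k(\fsl_N,f_m)\hookrightarrow\cF(n)\otimes\cS^{\otimes a}\otimes\Pi^{\otimes b}.
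\]
For $m=1$ this is an embedding of $L_k(\fsl_N)$, and every irreducible ordinary $L_k(\fsl_N)$--module is a submodule
of the right hand side.
\end{theorem}

\begin{corollary}\label{cor-main}
Every admissible affine vertex algebra $L_k(\fsl_N)$ is a subalgebra of a lattice vertex algebra. Every minimal model
$\cW_N(u,v)$ is a subalgebra of $\cF(n)$ for some $n$, and so of the lattice vertex algebra $V_{D_n}$.
\end{corollary}

\begin{remark}
The induction is effective. For $\cW_3(5,7)$ it passes through
\[
(3,2;7)\to(3,2;2)\to(1,2;2)\to(1,0;2)\to(1,0;1).
\]
For $L_{-2/3}(\fsl_2)$ it is the single step $(2,2;3)\to(1,1;1)$. There Theorem \ref{den}(b) recovers the two Ising
models, the parafermion cosets of $L_2(\fsl_2)\otimes L_2(\fsl_2)$, inside $\cF(4)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor-main}]
Put $M=u-N$ and $\kappa=u/v$. By Proposition \ref{euclid} with $F=\C$, some complete reduction of $\cE_v(N,M)$ maps to
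$\cF(n)$. It has the form
\[
\bigoplus_{(\lambda,\mu)\in Y(N,M)}H'(\sL_\kappa(\lambda))\otimes H''(\sL_\kappa(\mu)),
\]
where $H'$ and $H''$ are the iterated reductions for $\gl_N$ and $\gl_M$. It is non-zero, since it maps to $\cF(n)$. It
is therefore simple by Proposition \ref{hook}(b), and it embeds in $\cF(n)$. The iterated map $\iota$ is injective on the
simple algebra $\cE_v(N,M)$, so every factor in this sum is non-zero.

Let $\cB'$ be the product of the algebras $\cB_r$ which occur in $H'$. We obtain embeddings
\[
\sL_\kappa(\lambda)\hookrightarrow H'(\sL_\kappa(\lambda))\otimes\cB'\hookrightarrow\cF(n)\otimes\cB' .
\]
For $\lambda=0$ this is an embedding of vertex algebras, and in general it is an embedding of modules. On restriction to
$\fsl_N$, the weights $\lambda$ which occur give all irreducible ordinary $L_k(\fsl_N)$--modules.

We now count the factors of $\cB'$. A reduction $H_p$ for $\gl_l$ contributes $\sum_{r<p}(l-r)$ bosonic factors, and
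$p-1$ of them are copies of $\Pi$. This sum is half the dimension of the orbit $[p,1^{l-p}]$. The sizes $p$ which occur in
$H'$ are the parts of the partition of $\mathbb O_k$. For a partition $\nu$ of $l$ with transpose $\nu'$, the orbit has
dimension $l^2-\sum_j(\nu'_j)^2$. This formula shows that the contributions add up to $\frac12\dim\mathbb O_k$. The number
of copies of $\Pi$ is $N-\lceil N/v\rceil$. This proves the theorem for $m=1$.

For general $m$, we may assume that the first reduction in $H'$ is untwisted, because $\theta$ is an automorphism of
$\sL^N_\kappa$. The map $\iota$ then factors through $H_m(\sL^N_\kappa)\otimes\cB_1\otimes\dots\otimes\cB_{m-1}$. So
$H_m(\sL^N_\kappa)$ is non-zero, and by Proposition \ref{hook} it is the tensor product of $\cW_k(\fsl_N,f_m)$ and a
Heisenberg algebra. It embeds in the tensor product of $\cF(n)$ and the remaining factors of $\cB'$, which are counted by
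$a$ and $b$.

Finally, $\cF(n)=V_{\Z^n}$ has even part $V_{D_n}$, and $\cS\subset\Pi\subset V_{II_{1,1}}$. For $v\ge N$ and $m=N$ we have
$a=b=0$. The corollary follows.
\end{proof}

\end{document}
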